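\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MS}{SS}
\newcommand{\MSi}{\MS^{\infty}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The chord conjecture and connected sums]{The chord conjecture for cosphere bundles of connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Arnold's chord conjecture, for all closed Legendrians and all contact forms, in the cosphere bundle of a connected sum of closed manifolds of dimension at least three whose two fundamental groups are non-trivial and not both of order two. We also prove it in the cosphere bundle of every non-aspherical closed three-manifold. The length of the shortest chord is bounded independently of the Legendrian. The proof uses a higher analogue of the twisting of coefficients produced by a magnetic field.
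\end{abstract}

\maketitle

\section{Introduction}

A geodesic which leaves a submanifold at a right angle and later returns to it at a right angle is the simplest example of a Reeb chord. In general, if $\Lambda$ is a Legendrian submanifold of a contact manifold with a chosen contact form, a \emph{Reeb chord} of length $\ell>0$ is a Reeb trajectory, defined on $[0,\ell]$, with both ends on $\Lambda$. The chord conjecture, which goes back to Arnold \cite{Ar}, predicts that every closed Legendrian in a closed contact manifold has a chord for every contact form. In dimension five and higher it is open, even for the manifolds on which geodesic flows live.

Let $N$ be a closed connected manifold, and let $S^*N$ be its cosphere bundle with the standard co-oriented contact structure. We say that $N$ has the \emph{uniform chord property} if for every contact form $\alpha$ on $S^*N$ there is a constant $C$ such that every non-empty closed Legendrian submanifold has a Reeb chord of length at most $C$. This paper establishes the property for two classes of manifolds.

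\begin{thm}\label{thm:sum}
Let $N=N_1\#N_2$ be a closed connected manifold of dimension $n\ge3$. Assume that $\pi_1(N_1)$ and $\pi_1(N_2)$ are non-trivial and not both of order two. Then $N$ has the uniform chord property.
\end{thm}

\begin{thm}\label{thm:three}
Every closed connected three-manifold which is not aspherical has the uniform chord property.
\end{thm}

No assumption is made on the topology, the Maslov class or the fillability of the Legendrian. The summands in Theorem \ref{thm:sum} can be tori or hyperbolic manifolds, for example.

We recall the closest earlier work. Mohnke \cite{Mo} proved the conjecture for boundaries of subcritical Stein domains, and Hutchings and Taubes \cite{HT} proved it for all contact three-manifolds, which covers the case $n=2$. Ritter \cite{Ri} found chords on Legendrians with exact Lagrangian fillings from the vanishing of twisted symplectic cohomology, and Rabah \cite{Ra} has recently used generation criteria for a similar purpose. In an arbitrary cosphere bundle, Bro\'ci\'c, Cant and Shelukhin \cite{BCS} treated conormal Legendrians. Recent results on arbitrary Legendrians are due to Guo and Zhou \cite{GZ}, who proved the conjecture for $S^*T^3$, and to Shelukhin \cite{Sh}, who related it to non-orderability. To our knowledge, Theorem \ref{thm:sum} gives the first manifolds $N$ of dimension at least three with non-amenable fundamental group for which the conjecture is known in full in $S^*N$.

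Our starting point is an idea of Groman and Merry \cite{GM}. They show that adding a magnetic form $\sigma$ to the symplectic form of $T^*N$ amounts to twisting the coefficients of symplectic cohomology by the transgression of $\sigma$. If $\sigma$ has non-zero integral over a sphere $a$, the twisted theory vanishes, by a computation of Albers, Frauenfelder and Oancea \cite{AFO}. This forces closed Lagrangians to bound small discs. The reason for the vanishing is that the element $[a]-1\in H_0(\Omega^2N)$ dies in the homology of the loop space, while it acts invertibly on the coefficients.

We use this mechanism with two changes. We allow $[a]-1$ to be replaced by a homology class of $\Omega^2N$ of any degree, and we choose the twisting so that it is trivial along the given Legendrian. The importance of $\Omega^2N$ for closed orbits was brought out by Barraud, Damian, Humili\`ere and Oancea \cite{BDHO}.

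Here is the general statement. We use coefficients in $\kk=\Z/2$ unless indicated otherwise. Let $\Lambda\subset S^*N$ be a closed connected Legendrian, let $p\colon\Lambda\to N$ be the projection, and let $X$ be the homotopy fibre of $p$. Looping the connecting map $\Omega N\to X$ gives a homomorphism of Pontryagin rings
\[
\partial\colon H_*(\Omega^2N)\to H_*(\Omega X).
\]
The group $\pi_1(N)$ acts on the source.

\begin{df}\label{df:avoid}
Let $e\in H_*(\Omega^2N)$ be a homogeneous class with augmentation zero. We say that $\Lambda$ \emph{avoids} $e$ if
\[
\partial\big((g_1e)\cdots(g_re)\big)\ne0\qquad\text{for all $r\ge1$ and all $g_1,\dots,g_r\in\pi_1(N)$.}
\]
\end{df}

\begin{thm}\label{thm:main}
For every contact form $\alpha$ on $S^*N$ and every class $e$ as above, there is a constant $C(\alpha,e)$ such that every closed connected Legendrian which avoids $e$ has a Reeb chord of length at most $C(\alpha,e)$.
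\end{thm}

The case of an actual magnetic field reads as follows. It is close in spirit to \cite{Ri}, but needs no filling.

\begin{cor}\label{cor:magnetic}
Let $\sigma$ be a closed two-form on $N$ which does not vanish on $\pi_2(N)$. For every contact form, all closed connected Legendrians $\Lambda$ such that $p^*\sigma$ vanishes on $\pi_2(\Lambda)$ have a Reeb chord of uniformly bounded length.
\end{cor}

Theorem \ref{thm:sum} follows from Theorem \ref{thm:main} by a dimension count. The neck of the connected sum lifts to many independent $(n-1)$-spheres in the universal cover of $N$. The universal cover of $\Lambda$ is a connected $(n-1)$-manifold, so its top homology is too small to account for them all.

We prove Theorem \ref{thm:main} with microlocal sheaves, following the method of Tamarkin \cite{Ta,GS}, and do not use the Floer-theoretic analysis of \cite{GM}. Once $e$ acts invertibly, every sheaf with bounded microsupport is torsion of bounded order. On the other hand, a Legendrian which avoids $e$ and has no short chords produces such a sheaf with large torsion order. The second step combines Mohnke's construction \cite{Mo} with Guillermou's doubling \cite{Gu}. Doubled sheaves were used for quantitative purposes by Asano and Ike \cite{AI2}.

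\begin{rem}
We do not prove the conjecture for all cosphere bundles. No class is avoided if $N$ is aspherical, or more generally if $\Omega p$ has a right homotopy inverse. In particular, hyperbolic manifolds are out of reach of this method, and for most simply connected $N$ it applies only to some of the Legendrians.
\end{rem}

\textit{Outline:} Section \ref{sec:prelim} states the results that we quote, and Section \ref{sec:twisted} sets up twisted sheaves. Section \ref{sec:main} deduces Theorem \ref{thm:main} from two propositions, which are proved in Sections \ref{sec:vanishing} and \ref{sec:existence}. Corollary \ref{cor:magnetic} and Theorems \ref{thm:sum} and \ref{thm:three} are proved in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Microsupports}
For a manifold $M$, let $\Sh(M)$ be the unbounded derived $\infty$-category of sheaves of $\kk$-vector spaces. All functors, limits and colimits are derived. We write $\MS(F)\subset T^*M$ for the microsupport of $F$, and $\MSi(F)\subset S^*M$ for the image of its non-zero covectors. We need the following facts from \cite[Chapters 5 and 7]{KS}. For unbounded complexes see \cite{RS} and \cite[\S4]{GPS}.

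\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} If $f$ is non-characteristic for $F$, then $\MS(f^*F)\subset f^*\MS(F)$. If $f$ is proper on the support of $F$, then every covector in $\MS(f_*F)$ pulls back to a covector in $\MS(F)$ at some point of the fibre. If $\MS(F)\cap\MS(G)$ lies in the zero section, then $\MS(\sHom(F,G))\subset\MS(G)-\MS(F)$. A sheaf is locally constant if and only if $\MSi$ is empty. The sheaves with microsupport in a given closed set are stable under limits and colimits.
\item\label{M2} If $F\in\Sh(\R)$ has microsupport in $\{\tau\,dt:\tau\ge0\}$, then $\Gamma([t_0,t_1];F)\to F_{t_1}$ is an isomorphism for all $t_0\le t_1$.
\item\label{M3} Suppose that near a non-zero covector $\zeta\in T_b^*M$ the set $\MS(F)$ lies in a conic Lagrangian submanifold. Let $\varphi(b)=0$ and $d\varphi(b)=\zeta$, with the graph of $d\varphi$ transverse to this Lagrangian. Then the \emph{microstalk} $(\Gamma_{\{\varphi\ge0\}}F)_b$ is independent of $\varphi$ up to a shift.
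\end{enumerate}

Write $(x,t;\xi,\tau)$ for a point of $T^*(M\times\R)$. We identify $J^1M=T^*M\times\R$ with the subset $\{\tau>0\}$ of $S^*(M\times\R)$ by normalising $\tau=1$. Its contact form is $dt+\lambda$, where $\lambda=\xi\,dx$. Translation by $c$ in the variable $t$ is denoted by $T_c$, both on subsets and on sheaves.

\subsection{Two quantisation theorems}

\begin{thm}[Guillermou, Kashiwara and Schapira \cite{GKS}]\label{thm:gks}
Let $\psi_s$ be a compactly supported contact isotopy of $S^*M$. There are sheaves $K_s$ and $K_s^{-1}$ on $M\times M$ whose convolution functors are mutually inverse equivalences of $\Sh(M)$. They preserve compactness of supports, and $\MSi(K_s\circ F)=\psi_s(\MSi(F))$. For small $s$, both kernels are supported in any prescribed neighbourhood of the diagonal.
\end{thm}

\begin{thm}[Doubling]\label{thm:double}
Let $\Sigma\subset J^1M$ be a closed Legendrian submanifold, and let $U$ be a neighbourhood of its front in $M\times\R$. For all small $\varepsilon>0$ there is a sheaf with compact support in $U$, with $\MSi$ contained in $\Sigma\cup T_\varepsilon\Sigma$, and with non-zero microstalks along $\Sigma$.
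\end{thm}

This is Guillermou's construction \cite[Part 11]{Gu}, in the version for unbounded complexes given in \cite[\S7]{NS} and \cite[\S4]{KL}. Its input is a microsheaf on $\Sigma$, and over $\kk=\Z/2$ a non-zero one always exists. Indeed, microsheaves on $\Sigma$ are locally the same as local systems, and the autoequivalences of the derived category of $\kk$ form the discrete group of shifts. So the only twisting is by the Maslov class, and there is a microsheaf with stalk $\bigoplus_{j\in\Z}\kk[j]$.

\subsection{Double loop spaces and local coefficients}\label{sec:loops}
For a space $X$, let $\Loc(X)$ be the category of functors from $X$ to the derived category of $\kk$. Let $E\to N$ be a fibration. Parallel transport makes $\Omega_xN$ act on $\Loc(E_x)$. Looping once more, $\Omega_x^2N$ acts by automorphisms of the identity functor. Hence a class $e\in H_j(\Omega_x^2N)$ gives a natural morphism
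\[
\widehat e\colon W[j]\to W,\qquad W\in\Loc(E_x).
\]
The same holds for functors from $E_x$ to any other $\kk$-linear stable category. On the homology of the stalk $W_z$, the map $\widehat e$ is multiplication by the image of $e$ in $H_*(\Omega_zE_x)$.

The \emph{translates} of $e$ are the classes obtained from it by moving the base point along paths. We call $W\in\Loc(E_x)$ \emph{$e$-invertible} if all translates of $e$ based at $x$ act invertibly on $W$. This property is preserved by parallel transport, shifts, limits and colimits.

\section{Twisted sheaves}\label{sec:twisted}

\subsection{Definition}
Let $E\to N$ be a fibration. Over a contractible open set $B\subset N$, a \emph{twisted sheaf} is a functor $z\mapsto F_z$ from the homotopy type of $E|_B$ to $\Sh(B)$. These categories glue to a category of twisted sheaves on $N$. On a manifold which maps to $N$, such as $N\times\R$, we define twisted sheaves using the pulled-back fibration. For $E=N$ we recover ordinary sheaves. An ordinary sheaf can be tensored with a local system on the total space of the fibration to give a twisted sheaf.

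The stalk of a twisted sheaf at a point over $x$ is an object of $\Loc(E_x)$. We call the sheaf \emph{$e$-invertible} if all its stalks are. Its microsupport is, locally, the closure of the union of the sets $\MS(F_z)$.

Pullback, pushforward along maps over $N$, and tensor product with ordinary sheaves are computed locally on each $F_z$ separately. For twisted $F$ and $G$, the sheaf $\sHom(F,G)$ is an ordinary sheaf, given locally by $\lim_z\sHom(F_z,G_z)$. Therefore \ref{M1}--\ref{M3} hold for twisted sheaves. Pullback, pushforward with proper supports and tensor product preserve $e$-invertibility.

\begin{lem}\label{lem:isotopy}
Let $F\ne0$ be a compactly supported twisted sheaf on $N\times\R$, and let $\psi_s$ be a compactly supported contact isotopy of $J^1N$. There is a compactly supported twisted sheaf $G\ne0$ with $\MSi(G)=\psi_1(\MSi(F))$. If $F$ is $e$-invertible, so is $G$.
\end{lem}

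\begin{proof}
By subdividing the isotopy we may assume that the kernels $K_1^{\pm1}$ of Theorem \ref{thm:gks} are supported very close to the diagonal. There the two pullbacks of $E$ are identified by transport along short geodesics, so $G=K_1\circ F$ is defined. Near a given point, both $K_1\circ F$ and $K_1^{-1}\circ K_1\circ F$ depend only on the restriction of $F$ to the preimage of a small ball in $N$. Over this ball they are computed on each $F_z$ separately. The claims thus follow from Theorem \ref{thm:gks}.
\end{proof}

\subsection{Lipschitz sheaves}
Fix a Riemannian metric on $N$.

\begin{df}
A twisted sheaf $G$ on $N\times\R$ is \emph{Lipschitz} if it has compact support and $\MS(G)\subset\{|\xi|\le\tau\}$.
\end{df}

Write $*$ for convolution in the variable $t$. For Lipschitz $G$, \ref{M2} gives $G*\kk_{[0,\infty)}\cong G$. For $c\ge0$, the restriction $\kk_{[0,\infty)}\to\kk_{[c,\infty)}$ then induces Tamarkin's morphism
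\[
\tau_c(G)\colon G\to T_cG.
\]
It is also defined for pullbacks of $G$ along maps to $N$, and for their restrictions to locally closed subsets of the base. It is natural, commutes with these operations, and satisfies $\tau_{c+c'}=\tau_c\circ\tau_{c'}$, where we omit translations of morphisms from the notation.

The next lemma is a form of the interleaving estimate of \cite{GS,AI1}. For $f\colon Y\to N$ we write $f^*G$ for the pullback to $Y\times\R$.

\begin{lem}\label{lem:transport}
Let $G$ be Lipschitz, and let $f\colon\R\times Y\to N$, $(s,y)\mapsto f_s(y)$, be smooth with $|\partial_sf|<c$. Identify $f_0^*E$ with $f_1^*E$ by transport along this homotopy. There are morphisms
\[
u\colon f_0^*G\to T_cf_1^*G,\qquad v\colon f_1^*G\to T_cf_0^*G
\]
with $v\circ u=\tau_{2c}$. They commute with restriction to submanifolds of $Y$, and $u=\tau_c$ where the homotopy is stationary.
\end{lem}

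\begin{proof}
Put $H=f^*G$. For $s\in\{0,1\}$ and $t\in\R$, let
\[
R_{s,t}=\{(s',t'):0\le s'\le1,\ t'\le t-c|s-s'|\}.
\]
For fixed $y$, we claim that restriction from the sections of $H$ over $R_{s,t}$ to the stalk at the vertex $(s,t)$ is an isomorphism. Applying \ref{M2} to the vertical rays reduces us to the slanted upper edge. Parametrise this edge towards the vertex. The corresponding curve in $N\times\R$ has velocity $(\pm\partial_sf,c)$, on which every non-zero covector of $\MS(G)$ is positive. So \ref{M1} and \ref{M2} prove the claim.

By proper base change, taking sections over $R_{s,t}$ in families over $(y,t)$ therefore gives the sheaf $f_s^*G$. The inclusions $R_{1,t-c}\subset R_{0,t}$ and $R_{0,t-c}\subset R_{1,t}$ define $u$ and $v$. Their composite comes from $R_{0,t-2c}\subset R_{0,t}$, and restricting to $s'=0$ shows that it is $\tau_{2c}$. The last two assertions are clear from the construction.
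\end{proof}

\subsection{Morphisms}

\begin{lem}\label{lem:hom}
Let $G$ and $G'$ be Lipschitz.
\begin{enumerate}[label=(\alph*)]
\item If $G\ne0$ and $T_s\MSi(G)\cap\MSi(G)=\emptyset$ for $0<s<a$, then $\tau_c(G)\ne0$ for $0\le c<a$.
\item If $T_s\MSi(G)\cap\MSi(G')=\emptyset$ for all $s\in\R$, then $\Hom(G,T_cG')=0$ for all $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q(x,t,s)=(x,t)$ and $m(x,t,s)=(x,t+s)$. Let $\cH\in\Sh(\R)$ be the pushforward of $\sHom(q^*G,m^!G')$ to the $s$-axis. It has compact support. By adjunction,
\[
\Gamma_{[-c,\infty)}(\R;\cH)=\Hom(G*\kk_{[-c,\infty)},G')=\Hom(G,T_cG').
\]
Non-zero covectors in $\MS(m^!G')$ have a positive $ds$-component, while those in $\MS(q^*G)$ have none. So \ref{M1} applies, and shows that $\cH$ is locally constant near every $s$ with $T_s\MSi(G)\cap\MSi(G')=\emptyset$.

In case (b) this gives $\cH=0$. In case (a) take $G'=G$. Then $\cH$ is locally constant on $(-a,0)$, so $\Gamma_{[-c,0)}(\R;\cH)=0$. Hence composition with $\tau_c$ is an isomorphism $\Hom(G,G)\to\Hom(G,T_cG)$. It sends the identity to $\tau_c(G)$.
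\end{proof}

\section{Proof of the main theorem}\label{sec:main}

A contact form $\alpha$ on $S^*N$ identifies $S^*N$ with a fibrewise star-shaped hypersurface in $T^*N$, on which $\alpha$ is the restriction of $\lambda$. From now on we choose the metric so that this hypersurface lies in $\{|\xi|\le1\}$. Let $\phi^\theta$ be the Reeb flow, and put
\[
\iota\colon\Lambda\times[0,T]\times(0,1]\to T^*N,\qquad \iota(y,\theta,r)=r\,\phi^\theta(y).
\]

The proof rests on the following two propositions. The first plays the role of the vanishing of magnetic symplectic cohomology.

\begin{pr}\label{pr:vanishing}
Let $e\in H_*(\Omega^2N)$ be homogeneous with augmentation zero. There is a constant $C_0$, depending only on $e$ and the metric, such that $\tau_{C_0}(G)=0$ for every fibration $E\to N$ and every $e$-invertible Lipschitz sheaf $G$.
\end{pr}

\begin{pr}\label{pr:existence}
Let $\Lambda$ be a closed connected Legendrian with no Reeb chord of length at most $T$. Let $E\to N$ be a fibration, and let $d$ be a local system on $p^*E$ which is non-zero on every fibre. For every $0<c<T/8$ there is a Lipschitz sheaf $G$ with $\tau_c(G)\ne0$, such that the projection of $\MSi(G)\subset J^1N$ to $T^*N$ lies in the image of $\iota$. If $d$ is $e$-invertible on every fibre, then $G$ can be chosen $e$-invertible.
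\end{pr}

It remains to build the coefficients from the Legendrian.

\begin{lem}\label{lem:coefficients}
Suppose that $\Lambda$ avoids $e$. Let $E\to N$ be the fibration whose fibre over $x$ is the homotopy fibre of $p$ over $x$. There is a local system $d$ on $p^*E$ whose restriction to every fibre is non-zero and $e$-invertible.
\end{lem}

\begin{proof}
Constant paths give a section $y\mapsto z_y$ of $p^*E\to\Lambda$. The left Kan extension of $\kk$ along this section is a local system on $p^*E$, whose restriction to the fibre over $y$ is $W_y=(z_y)_!\kk$. The stalk of $W_y$ at $z_y$ is $C_*(\Omega X)$.

The $e$-invertible objects of $\Loc(E_x)$ form the right orthogonal of the cones of the translates of $e$ on the generators $z_!\kk$. So their inclusion has a left adjoint $L_x$. These adjoints commute with parallel transport, because the subcategories do. Applying them fibrewise gives a local system $d$ with restrictions $L_{p(y)}W_y$.

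As $\Lambda$ is connected, it suffices to show that one restriction is non-zero. List the countably many translates of $e$ at $p(y)$ as $e_1,e_2,\dots$, with each occurring infinitely often. Let $W_\infty$ be the colimit of the shifts of $W_y$ along $\widehat e_1,\widehat e_2,\dots$. These natural morphisms commute on the homology of stalks, so $W_\infty$ is $e$-invertible. By Definition \ref{df:avoid}, the unit of $H_*(\Omega X)$ has non-zero image in the homology of the stalk of $W_\infty$. The map $W_y\to W_\infty$ is therefore non-zero, and it factors through $L_{p(y)}W_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C_0>0$ be as in Proposition \ref{pr:vanishing}. Suppose that $\Lambda$ avoids $e$ and has no chord of length at most $T=9C_0$. Lemma \ref{lem:coefficients} and Proposition \ref{pr:existence} give an $e$-invertible Lipschitz sheaf with $\tau_{C_0}\ne0$. This contradicts Proposition \ref{pr:vanishing}.
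\end{proof}

\section{Proof of Proposition \ref{pr:vanishing}}\label{sec:vanishing}

We first work over one point of $N$ and then pass to all of $N$. This follows the pattern of the spectral sequence argument in \cite{AFO}.

\begin{lem}\label{lem:stalk}
Let $e\in H_*(\Omega_x^2N)$ have augmentation zero. There is a constant $c$, depending only on $e$ and the metric, such that for every Lipschitz sheaf $G$ the restriction $V=G|_{\{x\}\times\R}$ satisfies $\widehat e\circ\tau_c(V)=0$.
\end{lem}

\begin{proof}
Since we work modulo $2$, the class $e$ is carried by a map from a closed manifold $Z$ to $\Omega_x^2N$. Represent this map by a smooth map
\[
f\colon\R\times Z\times\R\to N,\qquad f(s,z,r)=x\ \text{ unless }(s,r)\in(0,1)^2.
\]
Choose $c>\sup|\partial_sf|$, and apply Lemma \ref{lem:transport} with $Y=Z\times\R$.

Both $f_0^*G$ and $f_1^*G$ are locally constant along $Y$. We regard them as local systems on $Y$ with values in the twisted sheaves on $\{x\}\times\R$. The first is constant with value $V$. The value of the second at $(z,r)$ is the transport of $V$ around the loop $f(\cdot,z,r)$. It equals $V$ for $r=0$ and $r=1$. Its holonomy along $\{z\}\times[0,1]$ is, by definition, the automorphism $\widehat z$ of $V$ given by the point $z\in\Omega_x^2N$, provided that we orient the $r$-axis suitably.

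Now $u$ is a morphism between these local systems, and it equals $\tau_c(V)$ for $r=0$ and $r=1$. So it provides a homotopy between the maps
\[
z\mapsto\widehat z\circ\tau_c(V)\qquad\text{and}\qquad z\mapsto\tau_c(V)
\]
from $Z$ to the space of morphisms $V\to T_cV$. The second map is constant, and hence sends a class with augmentation zero to zero. The first sends $e$ to $\widehat e\circ\tau_c(V)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:vanishing}]
Cover $N$ by small geodesic balls $B_1,\dots,B_l$ with centres $x_1,\dots,x_l$. Choose a translate of $e$ at each centre, and let $c$ be the largest of the resulting constants in Lemma \ref{lem:stalk}.

Let $G$ be $e$-invertible and Lipschitz, and put $V_i=G|_{\{x_i\}\times\R}$. The chosen translate acts invertibly on $V_i$, since it does so on stalks. Thus $\tau_c(V_i)=0$.

Contract $B_i$ to $x_i$ by a homotopy of speed less than some constant $c'$. By Lemma \ref{lem:transport} and naturality, the morphism $\tau_{2c'+c}$ of $G|_{B_i\times\R}$ factors through the pullback of $\tau_c(V_i)$. So it vanishes.

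Finally, suppose that $G'\to G''\to G'''$ is an exact triangle with $\tau_a(G')=0$ and $\tau_b(G''')=0$. Then $\tau_b(G'')$ lifts to $T_bG'$, and so $\tau_{a+b}(G'')=0$. The sheaf $G$ is an iterated extension of its restrictions, extended by zero, to the sets $\big(B_i\setminus\bigcup_{j<i}B_j\big)\times\R$. We may therefore take $C_0=l(2c'+c)$.
\end{proof}

\section{Proof of Proposition \ref{pr:existence}}\label{sec:existence}

\subsection{A Legendrian in the jet space}
Choose $A$ with $4c<A<T/2$. Since there are no chords of length at most $T$, the map $\iota$ is an embedding. It satisfies $\iota^*\lambda=r\,d\theta$.

Choose a figure-eight curve $\gamma$ in a rectangle $(0,T)\times(r_0,1)$, $r_0>0$, whose two lobes both have area $A$. Then $r\,d\theta$ is exact on $\gamma$. So $\iota(\Lambda\times\gamma)$ is an exact immersed Lagrangian, and it lifts to an embedded closed Legendrian
\[
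\Sigma\subset J^1N,\qquad\Sigma\cong\Lambda\times S^1.
\]
This is Mohnke's construction, with a figure-eight in place of a circle. The two lifts of a double point differ in height by $A$, and hence
\begin{equation}\label{eq:gap}
\Sigma\cap T_s\Sigma=\emptyset\qquad\text{for }0<|s|<A.
\end{equation}
The projection of $\Sigma$ to $T^*N$ lies in $Q=\iota(\Lambda\times[0,T]\times[r_0,1])\subset\{|\xi|\le1\}$.

\subsection{A non-zero twisted sheaf}
We cannot simply tensor a doubled sheaf with $d$, because $d$ is defined along $\Lambda$ and not near the front of $\Sigma$. We therefore add variables which separate the sheets of the front.

Choose a compactly supported smooth map $\vartheta\colon T^*N\to\R^m$ which is an embedding on $\{|\xi|\le2\}$, and let $\pi\colon T^*N\to N$ be the projection. The map $(\pi,\vartheta)$ embeds $Q$ in $N\times\R^m$. Let $U$ be a neighbourhood which deformation retracts onto the image. Since $Q$ deformation retracts onto $\Lambda$, the projection $U\to N$ factors through $p$ up to homotopy. So $d$ pulls back to a local system $d_U$ on $E|_U$ which is non-zero on every fibre.

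Write $(y,\eta)$ for points of $T^*\R^m$. For $\delta>0$, let $W\subset J^1\R^m$ be the Legendrian lift of the Whitney sphere,
\[
y=\delta u_0u,\qquad\eta=\delta u,\qquad t'=-\delta^2\big(u_0-\tfrac23u_0^3\big),\qquad(u_0,u)\in S^m.
\]
It is transverse to $\{\eta=0\}$, and meets it at the two points with $y=0$ and $t'=\pm h$, where $h=\delta^2/3$. These two points form the only double point of its Lagrangian projection. If $2h<A$, then by \eqref{eq:gap} the product
\[
\Sigma\times W=\{(w,y,\eta,t+t'):(w,t)\in\Sigma,\ (y,\eta,t')\in W\}
\]
is an embedded Legendrian in $J^1(N\times\R^m)$.

Let $\Psi$ be the contact lift of the time-one map of the Hamiltonian $\langle\eta,\vartheta(w)\rangle$. It preserves $\eta$. With the appropriate sign convention, it acts on $\{\eta=0\}$ by
\[
\Psi(w,y,0,t)=(w,y+\vartheta(w),0,t).
\]
Put $\Sigma'=\Psi(\Sigma\times W)$. For small $\delta$ the front of $\Sigma'$ lies in $U\times\R$. Moreover $\Sigma'$ is transverse to $\{\eta=0\}$, and
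\begin{equation}\label{eq:reduction}
\Sigma'\cap\{\eta=0\}=\{(w,\vartheta(w),0,t\pm h):(w,t)\in\Sigma\}.
\end{equation}

Theorem \ref{thm:double} gives an ordinary sheaf $F'$ with compact support in $U\times\R$, with $\MSi(F')\subset\Sigma'\cup T_\varepsilon\Sigma'$, and with non-zero microstalks along $\Sigma'$. We may assume that $\varepsilon<2h$ and $2h+\varepsilon<A$. Let $q\colon N\times\R^m\times\R\to N\times\R$ be the projection, and define the twisted sheaf
\[
F=q_!(F'\otimes d_U).
\]
It has compact support, and it is $e$-invertible if $d$ is. By \ref{M1} and \eqref{eq:reduction},
\begin{equation}\label{eq:four}
\MSi(F)\subset T_{-h}\Sigma\cup T_{-h+\varepsilon}\Sigma\cup T_h\Sigma\cup T_{h+\varepsilon}\Sigma.
\end{equation}
These four translates are disjoint by \eqref{eq:gap}.

\begin{lem}
The sheaf $F$ is non-zero.
\end{lem}

\begin{proof}
Take a point of $T_{-h}\Sigma$ lying over $b\in N\times\R$, and a test function $\varphi$ for it as in \ref{M3}. By proper base change,
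\[
(\Gamma_{\{\varphi\ge0\}}F)_b=\Gamma\big(q^{-1}(b);\,\Gamma_{\{\varphi\circ q\ge0\}}(F'\otimes d_U)\big).
\]
The restriction to $q^{-1}(b)$ of the sheaf on the right is supported where $d(\varphi\circ q)$ belongs to $\MS(F')$. By \eqref{eq:reduction} and the disjointness of the four translates, this happens at a single point, and there the covector lies on $\Sigma'$.

Since $\Sigma'$ is transverse to $\{\eta=0\}$, the graph of $d(\varphi\circ q)$ is transverse to the cone over $\Sigma'$ at that point. The right-hand side is therefore a shift of a microstalk of $F'$, tensored with the restriction of $d_U$ to a fibre. Both factors are non-zero and $\kk$ is a field.
\end{proof}

\subsection{Separating the translates}
Put $a=A/4$. Move the four translation parameters in \eqref{eq:four} linearly to $0$, $a$, $2a$ and $3a$. They remain distinct and within a distance less than $A$ of one another. By \eqref{eq:gap} this is an isotopy of embedded Legendrians, so it extends to a compactly supported contact isotopy of $J^1N$. Lemma \ref{lem:isotopy} gives a compactly supported twisted sheaf $G\ne0$ with
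\[
\MSi(G)\subset\Sigma\cup T_a\Sigma\cup T_{2a}\Sigma\cup T_{3a}\Sigma.
\]
It is $e$-invertible if $F$ is. It is Lipschitz, since $\MSi(G)$ projects into $Q$.

For $0<s<a$ and $0\le i,j\le3$, the number $s+(i-j)a$ is non-zero and smaller than $A$ in absolute value. So $T_s\MSi(G)$ is disjoint from $\MSi(G)$, by \eqref{eq:gap}. As $c<a$, Lemma \ref{lem:hom}(a) gives $\tau_c(G)\ne0$. This proves Proposition \ref{pr:existence}.\qed

\section{Applications}\label{sec:applications}

A chord of one component of a Legendrian is a chord of the whole, so we assume that $\Lambda$ is connected. A class $a\in\pi_k(N)$ with $k\ge2$ gives a based map $S^{k-2}\to\Omega^2N$. We write $e_a$ for the image of the generator of the reduced homology of $S^{k-2}$. For $k=2$ this is $[a]-1$.

\subsection{Magnetic fields}

\begin{proof}[Proof of Corollary \ref{cor:magnetic}]
Choose $a\in\pi_2(N)$ with $\sigma(a)\ne0$. The ring $H_0(\Omega X)=\kk[\pi_1X]$ contains $\kk[\pi_2(N)/p_*\pi_2(\Lambda)]$. Integration of $\sigma$ maps this subring to the group ring $\kk[\R]$, which is a domain. Every translate of $e_a$ goes to the non-zero element $[\sigma(a)]-1$. So $\Lambda$ avoids $e_a$, and Theorem \ref{thm:main} applies.
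\end{proof}

\subsection{Connected sums}
Let $\widetilde p\colon\widetilde\Lambda\to\widetilde N$ be a lift of $p$ to the universal covers, compatible with base points.

\begin{lem}\label{lem:spheres}
Let $a\in\pi_k(N)$ with $k\ge2$. Suppose that for each $g\in\pi_1(N)$ there is a map $c_g\colon\widetilde N\to S^k$ which has odd degree on $ga$, and such that $c_g\circ\widetilde p$ is null-homotopic. Then $\Lambda$ avoids $e_a$.
\end{lem}

\begin{proof}
The homotopy fibre $X'$ of $\widetilde p$ covers the base component of $X$. So $\Omega X'$ is a union of components of $\Omega X$, and $\partial$ takes values in the subring $H_*(\Omega X')$.

Given $g_1,\dots,g_r$, consider $c=(c_{g_1},\dots,c_{g_r})\colon\widetilde N\to P=(S^k)^r$. A null-homotopy of $c\circ\widetilde p$ gives a map $X'\to\Omega P$ extending $\Omega c$. Looping it gives a ring homomorphism $H_*(\Omega X')\to H_*(\Omega^2P)$ which sends $\partial(g_ie_a)$ to $e_{c_*(g_ia)}$.

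For $k\ge3$ the ring $H_*(\Omega^2S^k;\Z/2)$ is polynomial \cite[Chapter III]{CLM}, so $H_*(\Omega^2P)$ is a domain. The class $e_{c_*(g_ia)}\in H_{k-2}(\Omega^2P)=\kk^r$ is non-zero, since its $i$th coordinate is the degree of $c_{g_i}$ on $g_ia$ modulo $2$. For $k=2$, the classes $e_{c_*(g_ia)}$ are non-zero elements of the domain $H_0(\Omega^2P)=\kk[\Z^r]$. In both cases their product is non-zero.
\end{proof}

\begin{lem}\label{lem:orbits}
Let $N$ be as in Theorem \ref{thm:sum}. There are $a_1,a_2\in\pi_{n-1}(N)$ whose classes in $H_{n-1}(\widetilde N;\Z/2)$ are non-zero and lie in different $\pi_1(N)$-orbits.
\end{lem}

\begin{proof}
The preimage of the neck in $\widetilde N$ is a disjoint union of $(n-1)$-spheres. They are indexed by the edges of the Bass--Serre tree of $\pi_1(N_1)*\pi_1(N_2)$. Every vertex of this tree has valence at least two, and every edge has an endpoint of valence at least three. So the tree contains two disjoint bi-infinite geodesics. They lift to proper lines $\ell$ and $\ell'$ in $\widetilde N$, each of which crosses the spheres indexed by its edges once and misses the other spheres.

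Let $S$ and $S'$ be spheres crossed by $\ell$ and $\ell'$ respectively, and put $a_1=[S]$ and $a_2=[S]+[S']$. The class $a_1$ has odd intersection number with $\ell$, and $a_2$ has odd intersection number with both lines. Every translate of $a_1$ is a single sphere, and misses at least one of the two lines.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
The manifold $\widetilde N$ is connected and non-compact, so it is homotopy equivalent to a complex of dimension at most $n-1$. Hence $H=H_{n-1}(\widetilde N;\Z)$ is free abelian, and by Hopf's theorem every homomorphism $H\to\Z$ is induced by a map $\widetilde N\to S^{n-1}$.

If $\widetilde\Lambda$ is compact and $\widetilde p_*[\widetilde\Lambda]\ne0$, let $b\in H$ be a primitive class of which $\widetilde p_*[\widetilde\Lambda]$ is a multiple. Otherwise put $b=0$. By Lemma \ref{lem:orbits} we can choose $a\in\{a_1,a_2\}$ such that no translate $ga$ is congruent to $0$ or to $b$ modulo $2$. The group $H/\Z b$ is free, so for each $g$ there is a homomorphism $H\to\Z$ which vanishes on $b$ and is odd on $ga$. Let $c_g\colon\widetilde N\to S^{n-1}$ induce it.

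The manifold $\widetilde\Lambda$ is connected, orientable and of dimension $n-1$. If it is non-compact, then $H^{n-1}(\widetilde\Lambda;\Z)=0$. If it is compact, then $c_g\circ\widetilde p$ has degree zero. In either case $c_g\circ\widetilde p$ is null-homotopic, again by Hopf's theorem.

By Lemma \ref{lem:spheres}, every closed connected Legendrian thus avoids $e_{a_1}$ or $e_{a_2}$. Theorem \ref{thm:main} gives a chord of length at most $\max\{C(\alpha,e_{a_1}),C(\alpha,e_{a_2})\}$.
\end{proof}

\subsection{Three-manifolds}

\begin{proof}[Proof of Theorem \ref{thm:three}]
The uniform chord property descends from finite covers, since chords of the lifted Legendrian project to chords of the same length. By the prime decomposition and geometrisation, a non-aspherical closed three-manifold is finitely covered by $S^3$, by $S^1\times S^2$, or by a connected sum as in Theorem \ref{thm:sum}. It remains to treat the first two cases.

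If $N=S^3$, then $\widetilde p$ is null-homotopic because $\Lambda$ is a surface. Lemma \ref{lem:spheres} applies with $k=3$ and $c_g$ the identity, and Theorem \ref{thm:main} gives the bound.

Let $N=S^1\times S^2$. If $\pi_1(\Lambda)$ is infinite, then $\widetilde\Lambda$ is contractible. Lemma \ref{lem:spheres} applies with $k=2$ and $c_g$ the projection to $S^2$, and we conclude in the same way.

Suppose finally that $\pi_1(\Lambda)$ is finite. Let $N'\to N$ be the connected double cover, with the lifted metric and contact form, and let $\rho$ be its deck transformation. The preimage of $\Lambda$ has two components $\Lambda_0$ and $\rho\Lambda_0$. The map $\rho$ is a rotation of the circle factor, so it is homotopic to the identity by a homotopy of speed less than some constant $c$.

Assume that $\Lambda$ has no chord of length at most $T=17c$. Then the images of the maps $\iota$ associated with $\Lambda_0$ and $\rho\Lambda_0$ are disjoint. Apply Proposition \ref{pr:existence} to $\Lambda_0$, with $E=N'$ and $d=\kk$. We obtain an ordinary Lipschitz sheaf $G$ with $\tau_{2c}(G)\ne0$, such that $\MSi(G)$ and $\MSi(\rho^*G)$ have disjoint projections to $T^*N'$. By Lemma \ref{lem:transport}, the morphism $\tau_{2c}(G)$ factors through a morphism $G\to T_c\rho^*G$. By Lemma \ref{lem:hom}(b) every such morphism is zero. This contradiction completes the proof.
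\end{proof}

\end{document}
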